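\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[parfill]{parskip}
\usepackage{geometry}
\usepackage[colorlinks=true, citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tw}{tw}

\title{Finiteness of pseudo-Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed orientable 3-manifold carries at most finitely many smooth pseudo-Anosov flows up to orbit equivalence. There is no hypothesis on the JSJ decomposition, and the flows need not be transitive. On orientable manifolds, this proves the Finiteness Conjecture for all Anosov flows and for all transitive pseudo-Anosov flows. Along the way, we show that the link of singular orbits has finitely many possibilities up to homeomorphism.
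\end{abstract}

\maketitle

\section{Introduction}

A single $3$-manifold can carry as many Anosov flows as one likes, but no manifold is known to carry infinitely many. The \emph{Finiteness Conjecture}, Problem 2.31(b) of the K3 list, predicts that none does.

\begin{conj}
Every closed $3$-manifold carries only finitely many orbit equivalence classes of pseudo-Anosov flows.
\end{conj}

Barthelm\'e--Bowden--Mann \cite{BM24} settled the case of Reeb Anosov flows using contact geometry. After extensions of this method by Zung, Baldwin--Sivek--Zung and Chaidez--Pan, Barthelm\'e--Tsang--Zung \cite{BTZ26} proved finiteness for the flows that are strictly positive relative to a given link, and deduced finiteness of veering triangulations. Gabai--Li \cite{GL26} then proved the conjecture for hyperbolic manifolds. Bowden--Colin \cite{BC26} independently treated Anosov flows, and some pseudo-Anosov flows, on these manifolds.

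Less is known for toroidal manifolds. Barthelm\'e--Paulet \cite{BP26} obtain finiteness, in general after passing to a finite cover, for transitive flows that are skew on every hyperbolic JSJ piece. Bowden--Colin show that the free homotopy classes of closed orbits of an Anosov flow inside a hyperbolic piece have finitely many possibilities. In this article we treat all orientable manifolds.

\begin{thm}\label{thm:main}
Let $M$ be a closed orientable $3$-manifold. Then $M$ carries only finitely many smooth pseudo-Anosov flows up to orbit equivalence.
\end{thm}

Smoothness is meant in the usual sense, recalled in Section \ref{sec:prelim}. Every transitive topological pseudo-Anosov flow is orbit equivalent to a smooth one \cite{Sha,AT24}, so we get:

\begin{cor}
A closed orientable $3$-manifold carries only finitely many Anosov flows, transitive or not, and only finitely many transitive topological pseudo-Anosov flows, up to orbit equivalence.
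\end{cor}

Flows with a Birkhoff section are transitive, so this removes the link and the positivity hypothesis from \cite[Theorem 1.3]{BTZ26}. One step of the proof extends Li's theorem \cite{Li26} on singular orbits from atoroidal manifolds to all orientable ones, with homeomorphism in place of isotopy.

\begin{thm}\label{thm:sing}
Let $M$ be a closed orientable $3$-manifold. Up to homeomorphism of $M$, there are finitely many possibilities for the link of singular orbits of a topological pseudo-Anosov flow on $M$, together with its degeneracy curves.
\end{thm}

The strategy is as follows. We cut $M$ along the Birkhoff annuli that come from the JSJ decomposition, and drill out their boundary orbits and the singular orbits. The half-leaves issuing from the drilled orbits are called \emph{walls}. In Section \ref{sec:flow} we show that the flow is determined by the way in which the walls cross inside each complementary region. In Section \ref{sec:rigid} we show that the system of orbits and annuli has finitely many topological types.

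It remains to control the walls in a hyperbolic region. The flow is tangent to a positive and a negative contact structure, and by Colin--Giroux--Honda each has finitely many possibilities up to diffeomorphism. The two diffeomorphisms may differ by Dehn twists, so only curves inside a piece can be compared. In Section \ref{sec:contact} we show that the classical invariants of such curves count the segments of a shortest zigzag of leaves. In Section \ref{sec:main} we apply this to curves that travel far along the cusps, and recover the crossings of walls up to twisting.

\begin{rmk}[Relation to earlier work]
The idea of comparing the two contact structures in covers with cyclic fundamental group, by viewing them as spaces of contact elements of the orbit space, is due to Bowden--Colin \cite{BC26}, who use it to detect closed orbits. Section \ref{sec:contact} is a quantitative version, modelled on the relation between rectangular diagrams and pairs of Legendrian knots \cite{DP13}. Drilling orbits before applying \cite{CGH09} comes from \cite{BTZ26}. Propagating information through chains of lozenges is the method of \cite{BP26}, where it is used to recover the free homotopy data. Graphs of leaves like the one below are studied in \cite{BMPZ26}. For hyperbolic $M$ we quote \cite{GL26}.

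We do not treat non-orientable manifolds, or non-transitive topological flows without a smooth model, should any exist. See Section \ref{sec:questions}.
\end{rmk}

\section{Pseudo-Anosov flows and their walls}\label{sec:flow}

\subsection{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed orientable $3$-manifold. We refer to \cite{BM25} for pseudo-Anosov flows, their orbit space $\cO$, perfect fits and lozenges. We write $\Sigma$ for the link of singular orbits. A flow is \textbf{smooth} if it is smooth away from $\Sigma$, is the suspension of a linear prong map near each singular orbit, and has a hyperbolic splitting for a metric that is the model one near $\Sigma$; compare \cite[Definition 5.9]{AT24}. The \textbf{degeneracy curves} of a closed orbit are the curves in which its stable half-leaves meet a small tube around it.

Lozenges are open sets. A chain of lozenges is a \textbf{line} if consecutive lozenges share a side and these sides are all stable or all unstable. We use the following standard facts, for which see \cite{BM25}, and also \cite{Fen99} for (F3), \cite{BF13} for (F4) and \cite{Mos92,BBM24} for (F5).

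\begin{enumerate}[label=(F\arabic*)]
\item Two flows are orbit equivalent if there is a homeomorphism between their orbit spaces that preserves both foliations and is equivariant for an isomorphism of fundamental groups.
\item A leaf contains at most one periodic point. A nontrivial element that fixes the corners of a lozenge preserves no leaf meeting that lozenge.
\item Two nonseparated leaves are joined by a finite line of lozenges, and some nontrivial element preserves both leaves and these lozenges.
\item Suppose the flow is not a suspension Anosov flow. The group of an incompressible torus preserves a minimal bi-infinite chain of lozenges. This chain is unique unless it is a line. In that case the torus is called \textbf{scalloped}, there are exactly two such chains, both are lines, and each lozenge of one meets each lozenge of the other. On a transverse torus both induced foliations have closed leaves, and these lie in leaves of corners of the chains.
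\item The basins of the attractors have dense union. The stable leaf of a closed orbit in an attractor is dense in its basin. An attractor other than $M$ has a trapping neighborhood bounded by incompressible transverse tori. The same holds for repellers.
\end{enumerate}

\subsection{Walls and fences}

Let $\cC\supset\Sigma$ be a finite collection of closed orbits, $N=M\setminus\cC$ and $\Gamma=\pi_1N$. The orbit space $D$ of the lifted flow on $\widetilde N$ is the universal cover of $\cO$ minus the lifts of $\cC$. It is a plane with two transverse nonsingular foliations. We call the lifts of the orbits of $\cC$ \textbf{punctures}, and the leaves of $D$ that issue from punctures \textbf{walls}. Around each puncture there is a bi-infinite sequence of walls, alternately stable and unstable, with \textbf{quadrants} between them.

We coorient both foliations of $D$. We draw stable leaves horizontally with positive side above, and unstable leaves vertically with positive side on the right.

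Let $d$ be the distance in the graph whose vertices are the leaves of $D$ and whose edges are the pairs of crossing leaves. A \textbf{fence} is a sequence of disjoint leaves, alternately stable and unstable, in which each leaf separates its two neighbors. Any leaf crosses at most one leaf of a fence.

\begin{lem}\label{lem:fence}
\begin{enumerate}
\item If $h'$ separates $h$ from $h''$, then $d(h,h'')\ge d(h,h')+d(h',h'')-2$.
\item If $d(h,h')=k\ge3$, there is a fence $h=f_1,\dots,f_{k-1}=h'$. In any shortest path $h,v_1,\dots,v_{k-1},h'$, the leaf $v_i$ crosses $f_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Every path from $h$ to $h''$ contains a leaf crossing $h'$, which gives (1).

Item (2) is clear for $k=3$. For $k\ge 4$, let $U$ be the union of the leaves that cross $h$, and let $f_2$ be the boundary leaf of $U$ that separates $h$ from $h'$. Every leaf crossing $f_2$ enters $U$, so it is at distance at most $2$ from $h$. Hence $d(h,f_2)=3$ and $d(f_2,h')\ge k-1$. Equality holds by (1), and we conclude by induction. Finally, each of the $k-1$ leaves $f_i$ is crossed by some $v_j$, and no $v_j$ crosses two of them.
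\end{proof}

A \textbf{zigzag} is a path made of segments of leaves, alternately stable and unstable. Its \textbf{signed count} is
\[
(\#\{\text{segments going up}\}-\#\{\text{going down}\},\ \#\{\text{going right}\}-\#\{\text{going left}\})\in\Z^2 .
\]
A shortest path as in Lemma \ref{lem:fence} gives a zigzag whose $i$-th segment crosses $f_i$. The directions of its segments are therefore independent of the path. We let $\sigma(h,h')$ be the signed count of all its segments but the last.

A fence is \textbf{invariant} under $g\in\Gamma$ if it is bi-infinite and $g$ shifts it by some $k>0$ terms, its \textbf{period}. A $g$-invariant zigzag is \textbf{taut} if its $i$-th segment crosses the $i$-th leaf of such a fence, for all $i$. Segments of invariant zigzags are always counted per period.

\subsection{Regions}

Except in Sections \ref{sec:contact} and \ref{sec:singular}, we assume from now on that $M$ is not hyperbolic, Seifert fibered or a Sol manifold.

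Barbot--Fenley show that the JSJ tori are homotopic to quasi-transverse tori whose union is embedded away from closed orbits. They also show that a Seifert piece whose fiber is periodic is a neighborhood of a union of Birkhoff annuli, its spine. See \cite[Theorems D and F]{BF13} and \cite[Theorem 6.3.14]{BM25}. The other Seifert pieces are called \textbf{free}. We use these results in the following form.

\begin{prop}\label{prop:regions}
The lozenges in the minimal chains of the JSJ tori of $M\setminus\Sigma$ are the projections of finitely many Birkhoff annuli, whose interiors are embedded, disjoint, and miss $\Sigma$. Let $\cC$ be the union of $\Sigma$ and their boundary orbits, and let $Z$ be the union of $\cC$ and the annuli.
\begin{enumerate}
\item If $U$ is a regular neighborhood of a component of $Z$, then $U\setminus\Sigma$ is a neighborhood of an end, a collar of a JSJ torus, or a Seifert piece of $M\setminus\Sigma$. For some Seifert fibration of $U$, this component is the preimage of a spine of the base, and the orbits of $\cC$ lie over the vertices.
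\item Each component of $M\setminus Z$ is a hyperbolic piece of $M\setminus\Sigma$, a free Seifert piece with hyperbolic base, or a collar between the two chains of a scalloped torus.
\end{enumerate}
\end{prop}
\begin{proof}
Perform Fried surgery on $\Sigma$ along long slopes, far from the degeneracy slopes and from the Seifert fibers. The result is a pseudo-Anosov flow on a manifold with the same JSJ tori as $M\setminus\Sigma$. Each new singular orbit is either a geodesic of a hyperbolic piece or an exceptional fiber of a Seifert piece. In the second case the piece is periodic and the orbit lies on its spine.

Apply the results just quoted. Push each torus along the flow onto the Birkhoff annuli of its chain, in both directions if it is scalloped, and keep one annulus for each lozenge. Lozenges contain no singular points, so the surgery does not affect the interiors of the annuli.
\end{proof}

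We fix this $\cC$, which is nonempty. The components of $M\setminus Z$, and also their lifts to $\widetilde N$, are called \textbf{regions}. The lifted regions are the vertices of a tree, whose edges are the lifted annuli, which we identify with their lozenges in $D$. Orbits cross each edge in one direction only. Each wall \textbf{belongs} to the region that contains its germ at the puncture.

A boundary component of a lifted region $R$ is called a \textbf{cusp}. It carries a bi-infinite sequence of walls of $R$, each separating its neighbors. Two consecutive walls either bound a quadrant at a puncture, or are the two stable sides of a lozenge through which orbits exit $R$, or the two unstable sides of a lozenge through which orbits enter. The stabilizer of the cusp is $\Z^2$. It translates the sequence, with kernel generated by an element $a$ that is a power of the closed orbits on the cusp.

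A stable wall of $R$ meets no exit lozenge of $R$, because its orbits end in $R$. Symmetrically, an unstable wall meets no entrance lozenge. Consecutive walls are joined by arcs that either cross a lozenge or stay arbitrarily near a puncture. Therefore:
\begin{enumerate}
\item[(S)] No wall of $R$ separates two consecutive walls of a cusp of $R$.
\end{enumerate}

A \textbf{band} is a maximal string of consecutive walls of the same type. The walls of a band are crossed by the same leaves. If a cusp has an infinite band then its chain is a line, and by (F4) the region is a collar. In any other region we pick one wall in each band, equivariantly, and get a fence $(h_j)_{j\in\Z}$ for each cusp. Looking near the puncture between two consecutive bands, we see:
\begin{enumerate}
\item[(K)] Suppose $v$ crosses $h_j$. Then every leaf parallel to the band $h_j$ and sufficiently near it, on the side of $h_{j+1}$, crosses both $v$ and $h_{j+1}$. These leaves fill out one end of the interval of leaves that cross $h_{j+1}$. The same holds for $h_{j-1}$.
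\end{enumerate}

\begin{lem}\label{lem:V}
Let $(h_j)$ and $(h'_j)$ be the fences of two distinct cusps of a region. For signs $\epsilon,\epsilon'$, put $B_{\epsilon\epsilon'}=\inf_{j,j'}\big(d(h_j,h'_{j'})-\epsilon j-\epsilon'j'\big)\in\Z\cup\{-\infty\}$. Then
\[
d(h_j,h'_{j'})=\max_{\epsilon,\epsilon'}\,(\epsilon j+\epsilon'j'+B_{\epsilon\epsilon'}).
\]
\end{lem}
\begin{proof}
Let $z$ be a wall of the second cusp. By (K) and parity, $d(z,h_{j+1})-d(z,h_j)=\pm1$. If $z$ meets $h_j$ or lies before it, then a path from $z$ to $h_{j+1}$ crosses $h_j$ before it crosses $h_{j+1}$, so the sign is $+$. Symmetrically, the sign is $-$ if $z$ meets $h_{j+1}$ or lies after it.

So $j\mapsto d(z,h_j)$ first decreases and then increases, with unit slopes. It is thus the maximum of two affine functions. Apply this in each variable in turn.
\end{proof}

Free regions are described by the main theorem of \cite{BF21}: the flow in such a region is a hyperbolic blow-up of a finite cover of the geodesic flow of a compact hyperbolic orbifold with geodesic boundary. In this model the bands are the lifts to $\R$ of the gaps of the limit set. We record what this gives.
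\begin{enumerate}[label=(F\arabic*),start=6]
\item In a free region every band contains a lozenge, every unstable leaf meets an exit lozenge, and every stable leaf meets an entrance lozenge. The fiber translates all cusps by the same number of bands. The stable bands of all the cusps are linearly ordered in the leaf space. Between two consecutive stable bands of one cusp there is exactly one from each other cusp, in the cyclic order of the boundary components of the universal cover of the base. An unstable band $h_j$ crosses exactly the stable bands between $h_{j-1}$ and $h_{j+1}$, and the unstable bands are ordered like the stable bands that follow them.
\end{enumerate}

\begin{lem}\label{lem:dense}
The stable walls are dense in $D$, and so are the unstable walls.
\end{lem}
\begin{proof}
By (F5) and symmetry, it suffices to show that every attractor $\Lambda$ contains an orbit of $\cC$. Recall that $\Lambda$ is a closed union of unstable leaves. If it meets a lozenge of $Z$, then it meets a stable side and so contains a corner.

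Otherwise $\Lambda$ lies inside a region, which is hyperbolic because unstable leaves exit the other regions. Flowing a boundary torus of a trapping neighborhood forward puts it inside this region, where it is parallel to a JSJ torus. By (F4), $\Lambda$ contains a corner of a chain of that torus.
\end{proof}

\subsection{Diagrams}

\begin{defn}
The \textbf{pattern} of a flow consists of $Z$, the orientations of the orbits of $\cC$, the germs of their stable and unstable half-leaves, and the coorientations of the walls. For flows with the same pattern, the walls are indexed by the same $\Gamma$-set.

The \textbf{diagram} of a region records which of its walls cross. For two of its walls that are crossed by a common leaf, it also records their order along that leaf.
\end{defn}

The diagram depends only on the flow and the foliations inside the region. To \textbf{twist} a flow in a region is to replace it by its image under a homeomorphism supported in that region. Twisting changes neither the pattern nor the diagrams of the other regions.

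\begin{prop}\label{prop:diagram}
Two flows with the same pattern and the same diagram in every region are orbit equivalent.
\end{prop}
\begin{proof}
Let $u$ be an unstable wall of $R_0$ and $s$ a stable wall of $R_k$, where $R_0,\dots,R_k$ is a geodesic in the tree with edges $L_1,\dots,L_k$ and $k\ge1$. We claim that $u$ crosses $s$ if and only if:
\begin{itemize}
\item the flow crosses each $L_i$ from $R_{i-1}$ to $R_i$,
\item $u$ crosses the stable sides of $L_1$, and $s$ crosses the unstable sides of $L_k$, and
\item the unstable sides of $L_i$ cross the stable sides of $L_{i+1}$, for $1\le i<k$.
\end{itemize}
These conditions can be read from the pattern and the diagrams. They are sufficient because a lozenge is a product: if $u$ passes through $L_i$, then it crosses the stable sides of $L_{i+1}$, and at the last step it crosses $s$.

Conversely, an orbit in $u\cap s$ passes through all the $L_i$. Follow its stable leaf inside $L_i$ up to an unstable side of $L_i$. We do not leave $L_{i+1}$ on the way, since orbits in the unstable sides of $L_{i+1}$ start in $R_{i+1}$ and so never meet $R_i$. Hence this side of $L_i$ meets $L_{i+1}$, and the claim follows.

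Now let $s,s'$ be stable walls that cross $u$. Let $R$ be the last region common to the geodesics from $R_0$ to their regions. Each of $s,s'$ is either a wall of $R$ or lies between the stable sides of an exit lozenge of $R$. The two lozenges are distinct, so they meet $u$ in disjoint intervals, and these contain no points of walls of $R$. Thus the diagram of $R$ determines the order of $s$ and $s'$ along $u$. The same holds with stable and unstable exchanged.

So the bijection between the walls of the two flows preserves all crossings, and the order of the crossings along each wall. By Lemma \ref{lem:dense}, the rectangles bounded by walls cover $D$, and in each of them the map on crossing points extends uniquely to a homeomorphism. This gives a $\Gamma$-equivariant homeomorphism of the planes $D$ that preserves both foliations. It descends to the punctured orbit spaces and extends over the punctures. We conclude by (F1).
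\end{proof}

\section{From pseudo-Anosov flows to contact structures}\label{sec:contact}

In this section, $\cC$ is any finite collection of closed orbits that contains $\Sigma$.

\subsection{The two contact structures}

Assume for now that the foliations are coorientable. The following construction goes back to Mitsumatsu \cite{Mit95} and Eliashberg--Thurston \cite{ET98}.

\begin{lem}\label{lem:pair}
There are a positive contact structure $\xi_+$ and a negative contact structure $\xi_-$ on $N$, both tangent to the flow, with the following properties.
\begin{enumerate}
\item Along an orbit in $\widetilde N$, the projection of $\xi_\pm$ to $D$ sweeps monotonically through all the lines in one pair of opposite open quadrants. The two structures use different pairs.
\item Near $\cC$, each is isotopic to a model that depends only on the degeneracy curves and the coorientations.
\item Outside tubes around $\cC$, each is tight and has no Giroux torsion.
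\end{enumerate}
\end{lem}
\begin{proof}
Let $X$ generate the flow. Averaging the metric along orbits gives continuous $1$-forms $\eta^u,\eta^s$, with kernels tangent to the stable and unstable foliations respectively, such that $\mathcal L_X\eta^u=r_u\eta^u$ and $\mathcal L_X\eta^s=r_s\eta^s$ with $r_s<0<r_u$. Near a singular orbit with $2m$ prongs, we take them to be the pullbacks of $dp-p\,dt$ and $dq+q\,dt$ under $p+iq=z^m$. Elsewhere we smooth them, keeping $X$ in their kernels and changing the forms and their Lie derivatives only slightly.

Put $\alpha_\pm=\eta^u\pm\eta^s$ and $\xi_\pm=\ker\alpha_\pm$, and orient $M$ by the form $\mu$ with $\iota_X\mu=\eta^u\wedge\eta^s$. Up to small errors,
\[
\alpha_\pm\wedge d\alpha_\pm=\pm(r_u-r_s)\mu,\qquad \alpha_\pm\wedge d\eta^s=-r_s\mu .
\]
So $\xi_\pm$ are contact, and (1) follows from hyperbolicity.

For (2), a regular orbit is a Legendrian knot framed by its leaves, so it has a standard neighborhood. Near a singular orbit $\alpha_\pm=d(p\pm q)-(p\mp q)\,dt$, which is a branched cover of the same model.

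For (3), write $z=re^{i\vartheta}$ near a singular orbit and let $\chi(r)$ be a cutoff function with small support. Replace $\alpha_\pm$ by $\alpha_\pm+\varepsilon\chi\cdot(dt\pm r^2d\vartheta)$ and $\eta^s$ by $\eta^s+\varepsilon\chi r^2d\vartheta$. Where $\chi=1$, each of $\pm\alpha_\pm\wedge d\alpha_\pm$ and $\alpha_\pm\wedge d\eta^s$ is at least $r^{2m-2}+\varepsilon^2-O(\varepsilon r^m)$ times the standard volume form. This is positive for small $r$, uniformly in $\varepsilon$. Elsewhere positivity persists for small $\varepsilon$.

We now have a positive and a negative contact structure on the closed manifold $M$, both dominated by the exact form $d\eta^s$. So $M\times[-1,1]$ is a weak filling with exact symplectic form \cite{ET98}. It can be deformed to a strong filling, and either boundary component can be capped off \cite{Eli04}. Strongly fillable contact structures are tight and have no Giroux torsion \cite{Gay06}.
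\end{proof}

\begin{thm}[\cite{CGH09}; see {\cite[Theorem 3.2]{BTZ26}}]\label{thm:CGH}
On a compact $3$-manifold, the tight contact structures without Giroux torsion that have a given germ along the boundary fall into finitely many classes under diffeomorphisms fixing the boundary.
\end{thm}

\subsection{Legendrian cores}

Suppose that $g\in\Gamma$ has an invariant fence $(f_i)$ of period $k$. The fence leaves every compact set, so $A=D/g$ is an open annulus and $N_g=\widetilde N/g\cong A\times\R$ is an open solid torus. A \textbf{core} is a knot isotopic to the core circle of $N_g$, oriented like $g$.

Let $K_\pm$ be cores that are Legendrian for $\xi_\pm$. We write $\tw(K_\pm)$ for their twisting numbers with respect to a common framing, with signs chosen so that stabilization lowers both. The sum $\tw(K_+)+\tw(K_-)$ does not depend on the framing. Rotation numbers are computed in the trivialization of $\xi_\pm$ given by the flow.

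\begin{lem}\label{lem:cores}
We have $\tw(K_+)+\tw(K_-)\le-k/2$.

If $g$ has a taut zigzag for this fence, then equality is attained. In that case, for every pair attaining it, the signed count of the zigzag is a fixed linear function of the rotation numbers of $K_+$ and $K_-$.
\end{lem}
\begin{proof}
Choose coordinates $(x,y)\in\R/\Z\times\R$ on $A$ in which $f_i=\{x=x_i\}$. By Lemma \ref{lem:pair}(1), $(N_g,\xi_\pm)$ embeds in the space of cooriented contact elements of $A$, whose contact form is $\cos\theta\,dx+\sin\theta\,dy$. Lift this embedding to the cover in which $\theta$ takes real values over a fundamental domain.

Over $f_i$ the vector $\partial_y$ is tangent to a leaf, so $\sin\theta\ne0$ on the image. Thus $\theta\in(m_i\pi,(m_i+1)\pi)$ there, for some integer $m_i=m_i^\pm$. So the image lies in $F\times\R_y$, where $F$ is the $(x,\theta)$-annulus with the rays $\{x_i\}\times\big(\R\setminus(m_i\pi,(m_i+1)\pi)\big)$ removed.

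The contact structure on $F\times\R$ is $\R$-invariant, with dividing set $\{\theta\in\pi\Z\}$. This set consists of arcs, of which exactly $n_\pm=\sum_i|m_{i+1}^\pm-m_i^\pm|$ join the two ends of $F$, the sum being over one period. Cores of $N_g$ are isotopic in $F\times\R$ to the core of $F$. We measure twisting against the framing given by $F$, which for both signs is the framing given by the flow.

Giroux's semi-local Bennequin inequality \cite[Proposition 4.17]{Gir01} says the following. In a tight $\R$-invariant contact structure on a closed surface times $\R$, a Legendrian knot isotopic to a simple closed curve on the surface has twisting at most $-\frac12$ times the geometric intersection number of that curve with the dividing set.

Extend a large compact subannulus $F'\subset F$ to a closed surface, and extend the dividing set so that all the added complementary regions have positive genus. This creates no contractible dividing curves and no bigons with the core. The invariant contact structure is then tight by Giroux's criterion, and we get $\tw(K_\pm)\le-n_\pm/2$.

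The forms $\alpha_+$ and $\alpha_-$ have opposite signs on the stable direction and equal signs on the unstable direction. So the parity of $m_i^+-m_i^-$ alternates with $i$, and $n_++n_-\ge k$. This proves the inequality.

Now take a taut zigzag. It is embedded in $A$ and has $k$ corners. Let $c_j$ be the number of corners where the sum of the incoming and outgoing directions lies in the $j$-th quadrant. Tilt the segments slightly to have positive slope, round the corners of types $1$ and $3$, and turn the others into cusps. This gives the front of a Legendrian core for one of the two structures. Its twisting is $-(c_2+c_4)/2$ and its rotation number is $\pm(c_2-c_4)/2$, with a sign fixed by our conventions.

Tilting the other way gives a core for the other structure, with invariants $-(c_1+c_3)/2$ and $\pm(c_1-c_3)/2$. The twisting numbers add up to $-k/2$. The signed count is $\frac12(c_1+c_2-c_3-c_4,\ c_1-c_2-c_3+c_4)$, a linear function of the two rotation numbers.

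It remains to see that all cores with twisting $-n_\pm/2$ have the same rotation number. Any two of them are cores of a solid torus $V=F'\times[-y_0,y_0]$, which we may take to have convex boundary. The slice $\{x=x_i\}$ is a meridian disc whose boundary meets the dividing set of $\partial V$ twice. So $V$ is a standard neighborhood of a Legendrian knot \cite{Hon00}, and it embeds in $S^3$ as a neighborhood of the unknot with $tb=-1$. Cores of maximal twisting become unknots with $tb=-1$, and these have rotation number $0$ by Bennequin's inequality.
\end{proof}

\subsection{Comparing flows}

We now drop the assumption that the foliations are coorientable.

\begin{prop}\label{prop:compare}
Let $(\phi_n)$ be a sequence of smooth pseudo-Anosov flows with the same collection $\cC$ and the same degeneracy curves. After passing to a subsequence, there is a subgroup $\Gamma'\le\Gamma$ of index at most $2$ with the following properties.
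\begin{enumerate}
\item Suppose $g\in\Gamma'$ lies in a hyperbolic piece of $N$, or is a power of the fiber of a Seifert piece with hyperbolic base. Then the period of a $g$-invariant fence for $\phi_n$ is bounded independently of $n$.
\item Suppose $g\in\Gamma'$ lies in a hyperbolic piece and has taut zigzags for both $\phi_m$ and $\phi_n$. Then they have the same number of segments. Their signed counts differ by $\alpha_{m,n}(g)$, where $\alpha_{m,n}\colon\Gamma'\to\mathbb Q^2$ is a homomorphism that does not depend on $g$.
\end{enumerate}
\end{prop}
\begin{proof}
After passing to a subsequence, the foliations of all the flows are cooriented in the same cover of $N$, of degree at most $2$. We may also assume that the coorientations agree along $\cC$ and induce the same orientation. This cover is the complement of closed orbits in a branched cover of $M$, so we may replace $N$ by it.

By Lemma \ref{lem:pair} and Theorem \ref{thm:CGH}, we may assume that for all $m,n$ there are diffeomorphisms $\psi^\pm$ of $N$ carrying $\xi^m_\pm$ to $\xi^n_\pm$. Consider the mapping classes that are trivial on each hyperbolic piece and preserve the oriented fiber of each Seifert piece with hyperbolic base. By Mostow rigidity and the uniqueness of the JSJ decomposition, they form a subgroup of finite index. After passing to a further subsequence, all the $\psi^\pm$ lie in it.

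For $g$ as in (1), each $\psi^\pm$ then has a lift to $N_g$ that preserves a framed knot in the class $g$, up to isotopy. This lift preserves the longitudes at infinity, and hence the framings of cores. So a pair of Legendrian cores for $\phi_m$ gives a pair for $\phi_n$ with the same value of $\tw(K_+)+\tw(K_-)$. Applying Lemma \ref{lem:cores} to the image of one fixed pair proves (1).

In (2), the same argument bounds each number of segments by the other. So the image of an extremal pair is extremal. The map $\psi^\pm$ changes the trivialization of $\xi_\pm$ by a class in $H^1(N;\Z)$, and it changes rotation numbers by the value of this class on $g$. The last part of Lemma \ref{lem:cores} gives the claim.
\end{proof}

\section{Finiteness of patterns}\label{sec:rigid}

\subsection{Singular orbits}\label{sec:singular}

We use Liu's theorem that a closed orientable $3$-manifold admits degree one maps onto only finitely many $3$-manifolds, up to homeomorphism \cite[Corollary 1.3]{Liu20}.

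\begin{proof}[Proof of Theorem \ref{thm:sing}]
Cone a $p$-gon to its center, obtaining a wheel with $p$ spokes and $p$ rim edges. Replace each of its triangles by a one-holed torus, and call the resulting surface $S_p$.

Blow up each $p$-prong singular orbit to a torus, and glue in the mapping torus of the appropriate rotation of $S_p$. We do this so that $\partial S_p$ is the meridian and the stable half-leaves arrive at the midpoints of the rim edges. The result is a closed manifold $M^*$ with a degree one collapse $M^*\to M$.

Each added piece is Seifert fibered over a hyperbolic base, and it determines the meridian, the degeneracy slope and $p$. A Haken manifold contains finitely many systems of disjoint nonparallel incompressible tori, up to homeomorphism. So it suffices to show that there are finitely many possibilities for $M^*$. By Liu's theorem, it is enough to find a degree one map onto $M^*$ from a manifold in a finite list depending only on $M$.

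\emph{Straight paths.} Let $\overline M\to M^*$ be the pullback of the universal cover of $M$. For a singular point $v\in\cO$, let $W_v\subset\overline M$ be the union of the interior of its copy of $S_p\times\R$ and its $p$ stable half-leaves. The sets $W_v$ are disjoint, and $W_v$ cuts $\overline M$ into $p$ sectors, one for each rim vertex. Call $v$ a \emph{center} of a set of points if they occupy at least three of its sectors. By disjointness, three points have at most one center, and four points have at most two.

For a finite set $E$ of singular points, collapse each component of $\overline M\setminus\bigcup_{v\in E}W_v$ to a point and each $W_v$ onto $S_p$. This gives a map $r_E$ to a tree-like union $Y_E$ of surfaces, joined at rim vertices. The \emph{standard path} between two distinct rim vertices of $S_p$ is the rim edge if they are adjacent, and the union of two spokes otherwise. This defines standard paths in $Y_E$.

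A path in $\overline M$ with endpoints outside all the $W_v$ is \emph{straight} if its image under every $r_E$ is homotopic to the standard path. The space $\overline M$ is homotopy equivalent to a plane with handles, so an essential loop in it stays essential under some $r_E$. Hence straight paths are unique up to homotopy.

They also exist. Join the two endpoints by finitely many arcs, each lying in a flow box and crossing each $W_v$ at most once, through a half-leaf. The endpoints of these arcs have finitely many centers. For each center $v$, choose a spanning tree of the wheel that contains the required standard path. Reroute each crossing of $W_v$ along the half-leaf to $S_p$, through this tree, and back. For any other $v$, the path uses at most one rim edge. So its image in each $Y_E$ lies in a tree that contains the standard path.

\emph{The degree one map.} Fix a triangulation of $M$. Send its vertices to points of $M^*$ off the singular leaves, and its edges to straight paths, equivariantly in the covers.

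To each lifted simplex $\Delta$ we associate a complex $Y_\Delta$. For each center of the vertices of $\Delta$, take the spokes of $S_p$ that lead to their sectors, together with the one-holed tori between adjacent such spokes. Join these pieces and the vertices of $\Delta$ by arcs, in the tree-like way dictated by the sectors. There are finitely many possibilities for $Y_\Delta$, independently of the numbers of prongs, and each is homotopy equivalent to a graph.

Map $Y_\Delta$ to $\overline M$ by inclusion on the pieces and by straight paths on the arcs. For any $v$ that is not a center, the vertices and the pieces occupy at most two sectors. So the standard paths in $Y_\Delta$ map to straight paths. By uniqueness, these maps are compatible up to homotopy with the edges and with passing to faces.

The boundary of a triangle $\Delta$ is a product of at most three commutators in $\pi_1Y_\Delta$. Replace the triangle by a surface of genus at most $3$ mapping to $Y_\Delta$, chosen once for each possible model. The boundary of each tetrahedron $\Delta$ becomes a closed orientable surface, with one of finitely many maps to $Y_\Delta$. A map from such a surface to a graph extends over some handlebody, and again we choose one for each case.

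The handlebodies glue up to a closed manifold $M'$ from a finite list, with a map $M'\to M^*$. Since $M$ is aspherical, the composition $M'\to M^*\to M$ is homotopic to the map that collapses each handlebody to its tetrahedron. So $M'\to M^*$ has degree one.
\end{proof}

\subsection{Birkhoff annuli}

\begin{prop}\label{prop:patterns}
Up to homeomorphism, the smooth pseudo-Anosov flows on $M$ have finitely many patterns.
\end{prop}
\begin{proof}
Take a sequence of flows. By Theorem \ref{thm:sing}, we may assume that they share $\Sigma$ and its degeneracy curves. We pass to subsequences freely, and call a quantity \emph{bounded} if it takes finitely many values along the sequence.

Call a puncture \emph{ordinary} if it lies over a regular orbit and exactly two of the four quadrants there are lozenges of $Z$. It is \emph{straight} if these two quadrants are opposite, and \emph{bent} otherwise. By Proposition \ref{prop:regions}, the other punctures lie over $\Sigma$ or over branch vertices of the spines of Seifert pieces. An Euler characteristic count shows that these orbits are bounded in number.

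Let $C$ be a cusp with stabilizer $\Pi$. A $\Pi$-invariant family of punctures or bands along $C$ defines a homomorphism $\Pi\to\Z$, which counts how many members of the family are passed by each translation. We call it the \emph{count} of the family. Its kernel is $\langle a\rangle$ if the family is nonempty. The count of non-ordinary punctures is bounded, since their presence forces $a$ to be a Seifert fiber or a degeneracy slope.

\emph{Step 1: The count of straight punctures is bounded.}
Consider the plane $D$ obtained by drilling only $\Sigma$. In it, the straight punctures of $C$ are regular points. The leaves through distinct such points are disjoint by (F2), and each separates the earlier lozenges of the chain from the later ones. Taking alternately the stable and the unstable leaf gives a fence invariant under a power of each translation in $\Pi$. Its period is the corresponding count.

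Since $\Pi$ is the group of a JSJ torus of $M\setminus\Sigma$, it contains two independent elements to which Proposition \ref{prop:compare}(1) applies. Indeed, either one side of the torus is hyperbolic, or we can use the fibers on its two sides. If one side is the twisted $I$-bundle over the Klein bottle, we use the other fiber and its conjugate across that bundle. This proves Step 1.

\emph{Step 2: The count of bent punctures is bounded.}
A bent puncture shows three walls on one side, and the middle one is a band by itself. The region on that side is hyperbolic, by (F6). We bound the bent punctures whose middle wall is unstable; the others are symmetric.

Fix a hyperbolic region $R$, with group $H$. It is the interior of a fixed compact manifold $P$, which we triangulate. A \emph{run} is a maximal string of at least two successive stable bands of a cusp with no entrance lozenge between them. It suffices to bound the count $w$ of stable bands that lie in runs. Every finite run contains a wall that issues from a straight or non-ordinary puncture. So by Step 1, the number of runs passed by a given element of $\Pi$ is bounded.

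The chosen walls $h_j$ of a run cut $D$ into \emph{gaps}. Successive stable walls of a run issue from the same puncture or bound an exit lozenge. So, as in (S), no stable wall of $R$ outside a run separates two walls of that run. This has two consequences.
\begin{enumerate}[label=(\alph*)]
\item \emph{Three leaves lie in three distinct gaps of at most one run.} Suppose this holds for $\rho$, and let $\rho'$ be another run. Then $\rho'$ lies in one gap of $\rho$, and two of the leaves lie in other gaps. No wall of $\rho'$ separates these two.
\item \emph{The stable walls of one cusp meet at most two gaps of a run in another cusp.} Otherwise the middle one of three such walls would separate two walls of the run.
\end{enumerate}

Assign a stable wall of $R$ to each vertex of $\widetilde P$, equivariantly. For the vertices on a boundary plane, use translates of a single wall of the corresponding cusp, so that the two ends of a boundary edge differ by an element of a fixed finite set.

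For a run $\rho$ and an oriented edge, let $c_\rho$ be the signed number of chosen walls of $\rho$ that one passes in going between the walls assigned to its endpoints. Here each chosen wall is counted as lying in the gap after it. Summing over the runs of $C$, put
\[
c=\sum_\rho c_\rho,\qquad b=\sum_\rho\sgn c_\rho .
\]
These are cochains on $Q=\widetilde P/\Pi$. Since $P$ is hyperbolic, $\partial Q$ consists of a torus $T$ and planes. We note four properties.
\begin{itemize}
\item The cochain $c$ is a cocycle, and its restriction to $T$ represents $w$.
\item The restriction of $b$ to $T$ is bounded, because boundary edges pass boundedly many runs.
\item The coboundary $\delta b$ has bounded $\ell^1$-norm and vanishes on the planes. Indeed, $\delta\sgn c_\rho$ is $\pm1$ on a triangle whose vertices lie in three distinct gaps, and $0$ otherwise. By (a), a triangle of $\widetilde P$ contributes for at most one run, apart from the runs that contain one of its three walls. The vanishing is (b).
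\item The cochain $c-b$ has finite support. Indeed, join the two walls of an edge by a path of leaves. If $|c_\rho|\ge2$, one of these leaves crosses an unstable wall inside $\rho$, and so lies in an intermediate gap. By (a), this happens for finitely many runs.
\end{itemize}
Let $\bar c$ and $\bar b$ be the extensions by zero of $c|_T$ and $b|_T$. The restriction of $c-b$ to the planes is a compactly supported cocycle, so it is a compactly supported coboundary. Hence $\delta\bar c$ and $\delta\bar b-\delta b$ define the same class in $H^2_c(Q,\partial Q)\cong H_1(Q)=\Pi$.

The first cocycle represents the Poincar\'e dual of $w$, up to sign. The second is dual to a cycle of bounded length in the dual $1$-skeleton. Loops of bounded length represent finitely many conjugacy classes of $H$, and each conjugacy class meets $\Pi$ at most once. So $w$ is bounded.

\emph{Conclusion.} The numbers of orbits and annuli in $Z$ are now bounded. The Seifert fibration on each neighborhood $U$ in Proposition \ref{prop:regions} also has finitely many possibilities. This is clear for Seifert pieces. For a collar of a JSJ torus, the fiber generates the kernel of a nonzero bounded count.

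A compact $2$-orbifold has finitely many spines with a bounded number of edges, up to homeomorphisms that fix the boundary and the marked points. A finite index subgroup of these mapping classes lifts to homeomorphisms of $M$. So $Z$ has finitely many possibilities, and the rest of the pattern is a finite amount of data.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Ends of cusps}

Fix a flow and a lifted hyperbolic region $R$, with group $H$. Each cusp has two \textbf{ends}. For an end $\xi$, we write $\bar\xi$ for the opposite end, and $h^\xi_j$ for the fence of the cusp, indexed so that $j\to+\infty$ toward $\xi$.

The walls $h_j^\xi$ eventually lie on one side of any given leaf. We say that $\xi$ lies on that side, and we write $\xi\sim\eta$ if no leaf separates $\xi$ from $\eta$. For ends of distinct cusps, let $B(\xi,\eta)$ be the corresponding constant of Lemma \ref{lem:V}.

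If $\xi\not\sim\eta$, the proof of that lemma gives
\begin{equation}\label{eq:far}
d(h^\xi_i,h^\eta_j)=i+j+B(\xi,\eta)
\end{equation}
for all large $i$ and $j$. If $\xi\sim\eta$, then $d(h^\xi_i,h^\eta_j)=d(h^\xi_i,h^\eta_0)-j$ for $i\gg j\ge0$, so $B(\xi,\eta)=-\infty$.

Equivalent ends do occur: in a piece of a skew flow, all the cusps run parallel to one another.

\begin{lem}\label{lem:ends}
Either there are exactly two equivalence classes of ends, or every class has an infinite $H$-orbit.
\end{lem}
\begin{proof}
Suppose that a class $\infty$ has a finite orbit. If a cusp had no end in $\infty$, then $\infty$ would lie between two of its walls, and the translations of the cusp would give it an infinite orbit. So every cusp has an end in $\infty$, toward which we orient it. We must show that the other ends are all equivalent.

\emph{The cusps are monotone.} Let $(h_j)$ and $(h'_j)$ be two cusps. For large $j$, the wall $h_j$ separates the two ends of the second cusp. By (S) it crosses some band $h'_{j'}$, and it separates $h'_{j'-1}$ from $h'_{j'+1}$. By (K), these three parallel walls lie in this order on an arc of the leaf space. By symmetry, every large $j'$ occurs.

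Using periodicity, it follows that the stable walls of each cusp $C$ lie in order on a properly embedded line $A_C$ in the stable leaf space, and that any two of these lines share a ray toward $\infty$. The same holds for unstable walls. We choose the coorientations so that $\infty$ is on the positive side of every wall of $R$.

\emph{Every leaf $v$ that meets $R$ has $\infty$ on its positive side.} By Lemma \ref{lem:dense}, the positive side of $v$ contains a wall. It is connected and meets $R$, so it contains either a wall of $R$ or a point of a lozenge on $\partial R$. Starting there, (K) gives a zigzag that crosses all the later bands of that cusp and goes only up and right. This zigzag stays on the positive side of $v$.

\emph{There is no branching.} Suppose that the negative ends of $C$ and $C'$ are not equivalent. Then $A_C\ne A_{C'}$, so there are distinct leaves $\lambda\in A_C$ and $\lambda'\in A_{C'}$ that are nonseparated from above. Both meet $R$. Say that $\lambda'$ is the one on the right.

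Their projections to $\cO$ either lie in one leaf through an orbit of $\cC$, or are nonseparated. In the second case the lozenges given by (F3) lift to $D$, since the leaves just above $\lambda$ and $\lambda'$ sweep out a fundamental domain of each without meeting a puncture. In both cases we get an element $c\ne1$ that preserves $\lambda$, $\lambda'$ and an unstable leaf $u$ separating them. Moreover, one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The leaves $u$ and $\lambda'$ are the left and bottom walls of a quadrant at a puncture.
\item They make a perfect fit, and contain the left and bottom sides of a $c$-invariant lozenge $L$.
\end{enumerate}
The leaf $u$ meets $R$, because $R$ is connected.

The regions met by a leaf form a subtree, and no lozenge meets both $\lambda$ and $\lambda'$. So $R$ is the only region that meets both, and $c\in H$. Now consider a $c$-invariant leaf that meets $R$. Its closed orbit, or its germ at a puncture, lies in a $c$-invariant region. This region is $R$, since otherwise the leaf would meet a $c$-invariant lozenge of $Z$, contrary to (F2). In particular this applies to $u$ and $\lambda'$.

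In case (i), $u$ and $\lambda'$ are then consecutive walls of a cusp of $R$. Going around the puncture crosses one of them positively and the other negatively. This contradicts monotonicity.

In case (ii), $L$ is not a lozenge of $Z$, since its stable and unstable sides would then belong to different regions. So at each corner of $L$, both sides meet $R$. Hence $\infty$ lies above the top side of $L$ and to the right of its right side. These two sides make a perfect fit, so the two half-planes are disjoint. This is a contradiction.
\end{proof}

\subsection{Hyperbolic regions}

\begin{prop}\label{prop:hyp}
Let $(\phi_n)$ be a sequence of smooth flows with the same pattern, and let $R$ be a hyperbolic region. After passing to a subsequence and twisting in $R$, the diagrams of $R$ all agree.
\end{prop}
\begin{proof}
The region $R$ is a hyperbolic piece of $N$. Apply Proposition \ref{prop:compare} and put $H'=H\cap\Gamma'$. We may assume that all the flows fall in the same case of Lemma \ref{lem:ends}. In the first case we may also assume that they have the same two classes, since there are finitely many $H$-invariant partitions of the ends into two sets.

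We compare $\phi_1$ with $\phi_n$, using subscripts to distinguish their data. A pair $(\xi,\eta)$ of ends of distinct cusps is \emph{admissible} if the two ends are inequivalent for both flows. Walls $x=h_i^\xi$ and $y=h^\eta_j$ are \emph{far} if \eqref{eq:far} holds for both flows at all indices from $(i-2,j-2)$ onward. For far $x$ and $y$, put
\[
\delta(\xi,\eta)=d_n(x,y)-d_1(x,y)=B_n(\xi,\eta)-B_1(\xi,\eta),\qquad
\tau(\xi,\eta)=\sigma_n(x,y)-\sigma_1(x,y).
\]
Moving $x$ or $y$ one step outward adds one segment, whose direction is given by the pattern. So $\delta$ and $\tau$ do not depend on $x$ and $y$. The function $\delta$ is symmetric and $H$-invariant, and $\tau$ is $H'$-invariant.

Form a directed graph whose vertices are the finitely many $H'$-orbits of ends, with an edge from $[\xi]$ to $[\bar\eta]$ for each admissible pair $(\xi,\eta)$. Every edge lies on a closed walk. In the first case of Lemma \ref{lem:ends}, any two orbits that meet a common class are joined by an edge. In the second case any two orbits are, because a group is not a finite union of cosets of subgroups of infinite index.

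\emph{Step 1: Closed walks give taut zigzags.}
Let $(\xi_r,\eta_r)$, for $r\in\Z/m$, be a closed walk. Choose far walls $x_r,y_r$ and elements $g_r\in H'$ with $g_r\xi_{r+1}=\bar\eta_r$ and $g_rx_{r+1}=y_r$. This is possible because we can compose $g_r$ with translations of the cusp. The walls
\[
x_1,\quad y_1=g_1x_2,\quad g_1y_2=g_1g_2x_3,\quad\dots
\]
extend to a sequence invariant under $g=g_1\cdots g_m$. For both flows, each of them separates its two neighbors. Filling in by Lemma \ref{lem:fence} gives a $g$-invariant fence of period $\sum_r(d(x_r,y_r)-2)$.

To get a taut zigzag, we need shortest paths between consecutive walls such that the last leaf before each wall is also the first leaf after it. Let $I$ be the interval of leaves that cross $y_r$. By (K), the last leaf of the incoming path can be any leaf near one end of $I$. Likewise, the first leaf of the outgoing path can be any leaf near one end of $I$, possibly the other end. These choices at the two ends of one path are independent, since the walls are far.

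The element $a$ of this cusp fixes its walls and acts on $I$ without fixed points, in a direction determined by the pattern. Replace $g_r$ by a large even power of $a^{\pm1}$ times $g_r$, with the sign that pushes toward the incoming end. Then the two sets of leaves overlap, for both flows at once.

After doing this for every $r$, the element $g$ has taut zigzags for both flows. Proposition \ref{prop:compare}(2) gives
\begin{equation}\label{eq:walk}
\sum_r\delta(\xi_r,\eta_r)=0,\qquad \sum_r\tau(\xi_r,\eta_r)=\sum_r\alpha_{1,n}(g_r).
\end{equation}

\emph{Step 2: Crossings.}
By \eqref{eq:walk}, $\delta(\xi,\eta)=\beta_0(\xi)-\beta_0(\bar\eta)$ for some $H'$-invariant integer function $\beta_0$. Symmetrizing, and averaging over $H/H'$, we get
\begin{equation}\label{eq:shift}
\delta(\xi,\eta)=\beta(\xi)+\beta(\eta),
\end{equation}
where $\beta$ is $H$-invariant, takes values in $\frac14\Z$, and satisfies $\beta(\bar\xi)=-\beta(\xi)$.

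We claim that the relations $\sim_1$ and $\sim_n$ agree. Only the second case of Lemma \ref{lem:ends} needs an argument. Suppose, say, that $\xi\sim_n\eta$ and $\xi\not\sim_1\eta$. Let $t\in H'$ translate the cusp of $\eta$ toward $\eta$ by $l$ bands. Choose an end $\zeta$ that is equivalent to neither $\eta$ nor $\bar\eta$, for either flow.

For large $k$ the pair $(\xi,t^k\zeta)$ is admissible, and by \eqref{eq:shift} its value of $\delta$ does not depend on $k$. Index the walls of $t^k\zeta$ by transporting those of $\zeta$. For $\phi_1$, a wall $h^\eta_{kl-j_0}$, with $j_0$ fixed, separates $\xi$ from $t^k\zeta$. So Lemma \ref{lem:fence}(1) gives $B_1(\xi,t^k\zeta)\ge kl-O(1)$. For $\phi_n$, Lemma \ref{lem:V} gives $d_n(h^\xi_i,h^\eta_{kl})=i-kl+O(1)$ for large $i$. So the triangle inequality gives $B_n(\xi,t^k\zeta)\le-kl+O(1)$. This contradiction proves the claim.

Thus all the constants $B_n$ are obtained from the $B_1$ by adding $\beta(\xi)+\beta(\eta)$. A Dehn twist along a boundary-parallel torus of $R$ shifts the indices on one orbit of cusps. So it changes $\beta$ on that orbit by any chosen multiple of the translation length. Modulo these changes, $\beta$ has finitely many possibilities.

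After passing to a subsequence and twisting, we may therefore assume that $B_n$ is independent of $n$. By Lemma \ref{lem:V}, so are the distances between walls of distinct cusps. In particular the crossings agree.

\emph{Step 3: Orders.}
Apply Step 1 to the new sequence, with first term $\phi_1$. In \eqref{eq:walk} we may change the powers of $a$ and the translations in each $g_r$ without changing the left side. So $\alpha_{1,n}$ vanishes on the cusp groups in $H'$.

It follows that $\tau$ is determined by the restriction of $\alpha_{1,n}$ to $H'$ and by a function on the vertices of our graph. Hence $\tau$ lies in a finite dimensional space that does not depend on $n$. Each value of $\tau$ lies in $\Z^2$ and is bounded independently of $n$, because the distances no longer depend on $n$. So there are finitely many possibilities for $\tau$. After passing to a subsequence, we may assume that $\tau=0$.

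Let $h$ and $h'$ be walls of $R$ crossed by a common leaf $v$. If they belong to one cusp, the pattern gives their order. Otherwise, choose the ends $\xi,\eta$ that attain the maximum in Lemma \ref{lem:V} at $(h,h')$. By (K), there is a shortest path between far walls of $\xi$ and $\eta$ whose zigzag follows the first cusp to $h$, runs along $v$ to $h'$, and then follows the second cusp.

Every segment other than the one on $v$ crosses a wall of one of the two cusps, in a direction given by the pattern. So the signed count determines the direction of the segment on $v$. As $\tau=0$, the order of $h$ and $h'$ does not depend on $n$.
\end{proof}

\subsection{Finiteness of pseudo-Anosov flows}

\begin{prop}\label{prop:seifert}
Proposition \ref{prop:hyp} also holds for free regions and for collars.
\end{prop}
\begin{proof}
In a collar, every unstable wall crosses every stable wall by (F4), and the orders are given by the pattern.

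Let $R$ be free, with group $H$ and fiber $f$. Orient each cusp in the direction in which $f$ translates it. By (F6), the diagram is determined by the linear order on the stable bands. This order lifts one of the two cyclic orders that the base induces on the cusps, and we may assume that it is the same one for all $n$.

Two such lifts differ by shifting the indices on each cusp $C$ by an integer $\beta(C)$, where $\beta$ is defined up to adding a constant. Write $gfg^{-1}=f^{\chi(g)}$ for $g\in H$. Since both diagrams are $H$-invariant, $\beta(gC)-\chi(g)\beta(C)$ does not depend on $C$. The functions with this property form a finitely generated abelian group.

Suppose that $\beta=l\beta'$, where $l$ is the translation length of $f$ and $\beta'$ is an integer function. Extend $\beta'$ to a real function on the universal cover of the base, with the same equivariance. Rotating each fiber by this function is a homeomorphism of $R$ that is the identity on the boundary, and it realizes the shift $\beta$. So up to twisting there are finitely many diagrams.
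\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For hyperbolic $M$, this is the main theorem of \cite{GL26}. If $M$ is Seifert fibered, then every pseudo-Anosov flow on it is a skew Anosov flow \cite[Theorem 4.1]{BF13}, and \cite[Theorem 1.3]{BTZ26} applies with the empty link. If $M$ is a Sol manifold, then every such flow is the suspension of the monodromy or of its inverse \cite[Theorem 5.7]{BF13}.

In the remaining case, suppose that $(\phi_n)$ is an infinite sequence of smooth pseudo-Anosov flows on $M$, no two of them orbit equivalent. By Proposition \ref{prop:patterns}, after passing to a subsequence and applying homeomorphisms, they have the same pattern. Apply Propositions \ref{prop:hyp} and \ref{prop:seifert} to each of the finitely many regions in turn. This gives a subsequence that, after twisting, has the same diagram in every region. By Proposition \ref{prop:diagram} these flows are orbit equivalent, which is a contradiction.
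\end{proof}

\section{Discussion and further questions}\label{sec:questions}

\subsection{Smooth models}

Smoothness is used only to construct the contact structures of Lemma \ref{lem:pair}. To our knowledge, it is open whether every non-transitive topological pseudo-Anosov flow is orbit equivalent to a smooth one; see \cite{Iak25}. A positive answer would extend Theorem \ref{thm:main} to all topological flows.

\subsection{Non-orientable manifolds}

For non-orientable $M$, Theorem \ref{thm:main} shows that the lifts of the smooth flows to the orientation cover fall into finitely many orbit equivalence classes. We have not shown that this finiteness descends to $M$. What is missing is an equivariant version of Propositions \ref{prop:regions} and \ref{prop:patterns}.

\subsection{Effective bounds}

Our proof gives no explicit bound. It relies on the finiteness theorems of Liu and of Colin--Giroux--Honda, and it passes to subsequences repeatedly.

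\begin{quest}
Is there an algorithm that takes a triangulation of $M$ and lists the pseudo-Anosov flows on $M$ up to orbit equivalence?
\end{quest}

\end{document}
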